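\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{eg}{Example}

\newcommand{\z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\Str}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title[Poincar\'e complexes, $5$-manifolds and links]{On Poincar\'e complexes with arbitrary fundamental group, $5$-manifolds and links in $S^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify Poincar\'e complexes of every dimension $n\ge 3$ and with every fundamental group by their Postnikov $\lfloor n/2\rfloor$-type and a fundamental class in truncated twisted stable homotopy. A condition on cap products decides which invariants occur. We deduce the homeomorphism classification, including realization of the invariants, of all closed oriented topological $5$-manifolds whose fundamental group has cohomological dimension at most $3$ and satisfies the Farrell--Jones conjecture. We also classify the links of $3$-spheres in $S^5$ with such a group.
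\end{abstract}

\maketitle

\section{Introduction}

Smale \cite{Smale} and Barden \cite{Barden} listed the closed simply connected $5$-manifolds. For other fundamental groups, classifications have been obtained under restrictions on $\pi_2$. Hambleton and Su \cite{HS} treat a class of manifolds with group $\z/2$, and Kreck and L\"uck \cite{KL} those with surface group and $\pi_2=0$. Kreck and Su \cite{KS} show that for free groups and torsion free $\pi_2$ the cup product of the universal cover, together with characteristic classes, is a complete invariant. They regard this as a first step, and leave open which values their invariant takes.

We solve both the classification problem and the realization problem for a large class of groups, with no assumption on $\pi_2$. For homotopy types of Poincar\'e complexes we solve them for all groups and in all dimensions $n\ge3$.

The invariant is easiest to describe for a spin $5$-manifold $M$ with second Postnikov stage $P$. The spin bordism class of $M\to P$ has an image $\tau$ in the homology theory which retains only the coefficient groups $\Omega_0^{\rm spin}=\z$ and $\Omega_1^{\rm spin}=\z/2$. It refines the image $t\in H_5(P;\z)$ of the fundamental class by a term coming from $H_4(P;\z/2)$. For a general Poincar\'e complex of dimension $n$ we take the Postnikov stage $P$ of order $q=\lfloor n/2\rfloor$, retain the stable stems up to degree $n-q-2$, and twist by the part $\xi$ of the Spivak fibration which these stems see. We call $(P,\xi,\tau)$ the \emph{middle triple}. An abstract triple is \emph{nonsingular} if cap product with $t$ maps onto the homology of $P$ in degrees $n-q$ and $q+1$, for all local coefficients. The details are in section 2.

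\begin{theorem}\label{thm:PD}
For $n\ge3$ the middle triple gives a bijection from the homotopy types of $n$-dimensional Poincar\'e complexes to the isomorphism classes of nonsingular $n$-dimensional triples. Every isomorphism of middle triples is induced by a homotopy equivalence.
\end{theorem}

For $n=3$ the classification is due to Hendriks \cite{Hendriks} and a realization criterion to Turaev \cite{Turaev}. For $n=4$ the injectivity is due to Hambleton--Kreck \cite{HK} and Baues--Bleile \cite{BB}. St\"ocker \cite{Stocker} settled the simply connected case for $n=5$. For general $n$, Baues and Bleile classify by means of the Postnikov $(n-2)$-type, and Bleile, Bokor and Hillman \cite{BBH} prove a realization theorem when the universal cover is $(n-2)$-connected. Theorem \ref{thm:PD} uses only the lower half of the Postnikov tower, and its realization part has no connectivity hypothesis.

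A torsion free group $\pi$ is called a \emph{Farrell--Jones group} if $Wh(\pi)$ and $\widetilde K_i(\z\pi)$, $i\le0$, vanish and the assembly map $H_*(B\pi;\LL)\to L_*(\z\pi)$ is bijective. We call $\pi$ \emph{admissible} if it is a finitely presented Farrell--Jones group with $\cd\pi\le3$. By \cite{BL,BFL} this includes the torsion free fundamental groups of compact manifolds of dimension at most $3$, and all hyperbolic and CAT(0) groups with $\cd\pi\le3$. For an oriented $5$-manifold we take $\tau$ modulo an explicit subgroup parametrized by $\pi_2$, and call the result the \emph{reduced triple}.

\begin{theorem}\label{thm:five}
Closed oriented topological $5$-manifolds with admissible fundamental group $\pi$ are classified up to orientation preserving homeomorphism by the reduced triple and the Kirby--Siebenmann invariant $KS\in H_1(\pi;\z/2)$. The reduced triples which occur are exactly the nonsingular ones. If the universal cover is spin, $KS$ is determined by the reduced triple. Otherwise it can be prescribed arbitrarily.
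\end{theorem}

Let $L$ be an ordered oriented link of $3$-spheres in $S^5$. Surgery on $L$ gives a closed spin manifold with the same $2$-type as the complement of $L$. Let $\psi(L)$ consist of its reduced triple, with $\xi$ trivialized by the spin structure, and the conjugacy classes of the meridians. The next result extends the classification of simple knots \cite{Levine} and simple boundary links \cite{KS} in $S^5$.

\begin{theorem}\label{thm:link}
Two smooth links of $3$-spheres in $S^5$ with admissible groups are isotopic if and only if their invariants $\psi$ are isomorphic. A reduced triple with trivialized $\xi$ and admissible group $\pi=\pi_1(P)$, together with conjugacy classes $\mu_1,\dots,\mu_k$, comes from a locally flat link if and only if it is nonsingular, $H_2(P;\z)=0$, and the $\mu_i$ normally generate $\pi$ and form a basis of $H_1(\pi;\z)$.
\end{theorem}

\begin{remark}
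The precise form of Theorem \ref{thm:five} is Theorem \ref{thm:precise}. It implies that every closed oriented $5$-manifold with admissible group and spin universal cover is a Borel manifold in the sense of \cite{KL}. It also gives the smooth classification when $H_2(\pi;\z/2)=0$. For the other admissible groups we determine the diffeomorphism type only up to $|H_2(\pi;\z/2)|$ possibilities.
\end{remark}

\begin{remark}
The principle that the lower half of a manifold and a bordism class should determine the whole is that of Kreck's modified surgery \cite{Kreck}. Theorem \ref{thm:PD} is a counterpart for Poincar\'e complexes in which no surgery obstruction appears. For the uniqueness we follow the method of Klein and Williams \cite{KW}, who stabilize a lifting problem and then apply Poincar\'e duality to the obstruction. The existence proof uses Costenoble--Waner duality \cite{MS}. The self-equivalences in section 4 play the role which Novikov's pinch maps play in dimension $4$ \cite{CH}.
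\end{remark}

The invariants are defined in section 2, and the theorems are proved in sections 3, 4 and 5. In the Appendix we express the invariants in terms of group homology when $\cd\pi\le2$ and $\pi_2$ is torsion free. There we answer the realization question of \cite{KS}, and show that for $\pi=\z^2$ the reduced triple already carries more information than $t$.

\section{The middle triple and the statement of the main theorem}

Throughout, $n\ge3$, $q=\lfloor n/2\rfloor$ and $m=n-q-2$. Poincar\'e complexes are connected, finitely dominated, and satisfy duality for all local coefficients \cite{WallP}. A map is $k$-connected if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$. A spectrum is $k$-connective if $\pi_i=0$ for $i<k$.

Let $R_r$ be the truncation of the sphere spectrum with homotopy groups in degrees $0,\dots,r$. It is a commutative ring spectrum, and $R_0=H\z$. Fix $R=R_r$. A \emph{system} on a space $B$ is a local system $Z$ of $R$-module spectra \cite{ABGHR,MS}. The groups $H_*(B;Z)$ and $H^{-*}(B;Z)$ are the homotopy groups of its homotopy colimit and limit. Tensor products of systems are taken fibrewise over $R$. Modules over $\z[\pi_1B]$ are regarded as systems through $R\to H\z$.

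A \emph{line} is a system $\xi$ with fibre $R$. Lines are classified by $BGL_1R$, the $(r+1)$-type of $BG$. For a module $N$ we write $N'=N\otimes\pi_0\xi$. An \emph{$R$-fundamental class} of an $n$-dimensional Poincar\'e complex $X$ is a line $\xi$ with a class $[X]\in H_n(X;\xi)$ whose image in $H_n(X;\z')$ is an ordinary fundamental class.

\begin{lemma}\label{lem:dual}
An $R$-fundamental class exists and is unique up to isomorphism. For every bounded below system $Z$, the map $\cap[X]\colon H^i(X;Z)\to H_{n-i}(X;Z\otimes\xi)$ is bijective.
\end{lemma}

\begin{proof}
For existence, smash the Spivak fibration with $R$ and use its normal invariant \cite{WallP}. If $Z$ has a single homotopy group, the last assertion is ordinary duality. The general case follows by induction on the Postnikov tower of $Z$, because $X$ is finitely dominated and so only finitely many stages matter in each degree. If $(\xi_1,[X]_1)$ is a second fundamental class, then $[X]_1=u\cap[X]$ for a unique $u\in H^0(X;\xi_1\otimes\xi^{-1})$. The map $u\colon\xi\to\xi_1$ is bijective on $\pi_0$, and is therefore an equivalence.
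\end{proof}

An \emph{$n$-dimensional triple} $(P,\xi,\tau)$ consists of
\begin{enumerate}
\item a connected CW complex $P$ with finite $(q+1)$-skeleton and $\pi_i(P)=0$ for $i>q$;
\item an $R_m$-line $\xi$ on $P$;
\item a class $\tau\in H_n(P;\xi)$.
\end{enumerate}
An isomorphism of triples is a homotopy equivalence, covered by an equivalence of lines, which preserves $\tau$. Let $t\in H_n(P;\z')$ be the image of $\tau$. The triple is \emph{nonsingular} if
\begin{equation}\label{eq:ns}
\cap\,t\colon H^{n-i}(P;N)\longrightarrow H_i(P;N')\quad\text{is onto for } n-q\le i\le q+1
\end{equation}
and every module $N$ over $\Lambda=\z[\pi_1P]$. For odd $n$ only one value of $i$ occurs.

Let $X\to P$ be the $q$-th Postnikov stage of a Poincar\'e complex. Since $m+1\le q$, the space $BGL_1R_m$ is a $q$-type, so $R_m$-lines on $X$ and on $P$ are the same. Pushing the $R_m$-fundamental class forward we obtain the \emph{middle triple} of $X$. It is nonsingular, since for the relevant $i$ the map \eqref{eq:ns} is the composite
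$$H^{n-i}(P;N)\cong H^{n-i}(X;N)\cong H_i(X;N')\twoheadrightarrow H_i(P;N').$$
For oriented complexes we include a trivialization of $\pi_0\xi$ in the triple and require isomorphisms to preserve it.

Now let $n=5$ and consider oriented triples. Then $P$ is a $2$-type, and $\xi$ is an $R_1$-line classified by a class $w\in H^2(P;\z/2)$. For a Poincar\'e complex this class is $w_2$. Put $E_*(P)=H_*(P;\xi)$. There is an exact sequence
\begin{equation}\label{eq:E}
H_6(P;\z)\xrightarrow{d}H_4(P;\z/2)\xrightarrow{\eta}E_5(P)\to H_5(P;\z)\xrightarrow{d}H_3(P;\z/2),
\end{equation}
in which $d$ is reduction mod $2$ followed by the dual of $Sq^2+w$. For lines coming from oriented vector bundles this formula follows from the Thom isomorphism (compare \cite{Teichner}). It holds in general since $d$ is an operation of degree two parametrized by $K(\z/2,2)$, and $BSO\to K(\z/2,2)$ is $4$-connected.

Write $\pi=\pi_1(P)$, $A=\pi_2(P)$ and $A_0=\ker(w\colon A\to\z/2)$. Let $K=K(A,2)$ be the universal cover of $P$. An element $a\in A$ determines a map $a\colon\CP^\infty\to K\to P$. Define
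$$j\colon A_0\to E_5(P),\qquad j(a)=\eta\, a_*[\CP^2].$$

\begin{lemma}\label{lem:j}
The map $j$ is additive and factors through $H_0(\pi;A_0/2A)$.
\end{lemma}

\begin{proof}
The difference $(a+b)_*[\CP^2]-a_*[\CP^2]-b_*[\CP^2]$ is the image of $[\CP^1\times\CP^1]$ under $(a,b)\colon\CP^\infty\times\CP^\infty\to P$. The class $w$ pulls back to zero, and there $[\CP^1\times\CP^1]=d[\CP^2\times\CP^1]$. So $j$ is additive. For every $b\in A$ we have $(2b)_*[\CP^2]=4b_*[\CP^2]$, so $j(2A)=0$. Finally, the maps $a$ and $ga$ are freely homotopic for $g\in\pi$.
\end{proof}

The \emph{reduced triple} is $(P,\xi,\bar\tau)$, where $\bar\tau$ is the class of $\tau$ in $E_5(P)/j(A_0)$. It determines $t$, so nonsingularity still makes sense. We regard the Kirby--Siebenmann class of a closed $5$-manifold as an element of $H_1(\pi;\z/2)$ by duality. The following theorem contains Theorem \ref{thm:five}.

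\begin{theorem}\label{thm:precise}
Consider closed connected oriented topological $5$-manifolds with admissible fundamental group $\pi$.
\begin{enumerate}
\item An isomorphism between the reduced triples of two such manifolds is induced by an orientation preserving homeomorphism if and only if it preserves $KS$. If $A_0=A$, it always does.
\item Every nonsingular reduced triple with group $\pi$ is that of such a manifold. If $A_0\ne A$, then $KS$ can be prescribed.
\item A manifold with $KS=0$ has at most $|H_2(\pi;\z/2)|$ smooth structures, up to diffeomorphisms homotopic to the identity.
\end{enumerate}
The first assertion of (2) also holds for finitely presented Farrell--Jones groups with $\cd\pi=4$.
\end{theorem}

\begin{remark}\label{rem:Wu}
In view of \eqref{eq:E}, for all these groups $(P,w,t)$ comes from a closed oriented topological $5$-manifold if and only if $P$ has a model with finite $3$-skeleton, $\cap\,t\colon H^2(P;N)\to H_3(P;N)$ is onto for all $N$, and $\langle Sq^2x+wx,t\rangle=0$ for all $x\in H^3(P;\z/2)$.
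\end{remark}

\section{Proof of Theorem \ref{thm:PD}}

Let $R=R_r$ with $r\ge m$. We also write $R$ for the constant system on $P$. For a map $X\to P$ with homotopy fibre $F$, let $R[X]$ be the system on $P$ with fibre $R\wedge F_+$. Then $H_*(P;R[X]\otimes Z)=H_*(X;Z)$, compatibly with cap products by classes from $P$. The map $F\to *$ gives $\varepsilon\colon R[X]\to R$. We denote cofibres by quotients; thus $R/R[X]$ has fibre $R\wedge\Sigma F$.

\begin{lemma}\label{lem:hur}
If $F$ is $q$-connected, then $F\to\Omega^\infty(R\wedge F)$ is $n$-connected.
\end{lemma}

\begin{proof}
The map $F\to\Omega^\infty\Sigma^\infty F$ is $(2q+1)$-connected by Freudenthal's theorem, and $\Sigma^\infty F\to R\wedge F$ is $(q+r+2)$-connected. Both numbers are at least $n$.
\end{proof}

\begin{proposition}\label{prop:lift}
Let $X_0\to P$ and $X\to P$ be $(q+1)$-connected maps from $n$-dimensional Poincar\'e complexes, and let $\xi$ be an $R$-line on $P$. Suppose that $[X_0]\in H_n(X_0;\xi)$ and $[X]\in H_n(X;\xi)$ are fundamental classes with the same image in $H_n(P;\xi)$. Then there is a homotopy equivalence $f\colon X_0\to X$ over $P$ with $f_*[X_0]=[X]$.
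\end{proposition}

\begin{proof}
The system $Z=(R/R[X])\otimes\xi$ is $(q+2)$-connective, and $P$ is obtained from $X_0$ by attaching cells of dimension at least $q+2$. Hence $H_i(X_0;Z)\to H_i(P;Z)$ is bijective for $i\le2q+2$, in particular for $i=n,n+1$. Compare the long exact sequences of
$$R[X]\otimes\xi\to\xi\to Z$$
on $X_0$ and on $P$. A diagram chase gives $v\in H_n(X_0;R[X]\otimes\xi)$ which maps to $[X_0]\in H_n(X_0;\xi)$ and to $[X]\in H_n(P;R[X]\otimes\xi)$.

By Lemma \ref{lem:dual}, $v=s\cap[X_0]$ for some $s\in H^0(X_0;R[X])$, and $\varepsilon s=1$. So $s$ is represented by a section of the fibration over $X_0$ whose fibre is
$$\Phi=\mathrm{hofib}_1\bigl(\Omega^\infty(R\wedge F_+)\to\Omega^\infty R\bigr).$$
There is a natural map $F\to\Phi$. After a base point is chosen, it becomes the map of Lemma \ref{lem:hur}, so it is $n$-connected. As $X_0$ has no cohomology above degree $n$, the section lifts to the fibration with fibre $F$. This lift is a map $f\colon X_0\to X$ over $P$, and $f_*[X_0]$ is the image of $s\cap[X_0]$, which is $[X]$.

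Being a map over $P$, $f$ induces isomorphisms on $\pi_1$, and on homology and cohomology with local coefficients in degrees $\le q$. The formula $f_*(f^*c\cap[X_0])=c\cap[X]$ gives isomorphisms on homology in degrees $\ge n-q$. Since $n-q\le q+1$, $f$ is a homotopy equivalence.
\end{proof}

For the realization we first construct the system $R[X]$, and then the space $X$. Systems on $P$ are the same as modules over the connective ring spectrum $R\wedge(\Omega P)_+$, whose $\pi_0$ is $\Lambda$. We use the usual cell theory of such modules, an $i$-cell being a free module on one generator of degree $i$. A bounded below system $Z$ has a cellular chain complex of free $\Lambda$-modules, which computes $H_*(P;Z\otimes N)$. The first nonzero homotopy group of the fibre of $Z$ is the first nonzero homology group of this complex. The system $R[X]$ has one cell for each cell of $X$.

\begin{lemma}\label{lem:desusp}
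Let $P$ have finite $(q+1)$-skeleton, and let $Y\to R$ be a $(q+1)$-connected map of systems. Suppose that the chain complex of $Y$ is equivalent to a finite complex of finitely generated projective modules in degrees $\le n$. Then $Y\simeq R[X]$ over $R$, for a $(q+1)$-connected map $X\to P$ with $X$ finitely dominated.
\end{lemma}

\begin{proof}
For $i\ge q$ we construct $(q+1)$-connected maps $X_i\to P$ and lifts $R[X_i]\to Y$ of $\varepsilon$ such that $Y/R[X_i]$ is $(i+1)$-connective. Let $X_q$ be the $(q+1)$-skeleton of $P$. A lift exists and has the required property, because $R/Y$ and $R/R[X_q]$ are $(q+2)$-connective.

Suppose $X_i$ is given, with $i<n$, and let $F_i$ be its homotopy fibre over $P$. Choose generators of the $\Lambda$-module $\pi_{i+1}(Y/R[X_i])$. They define a map $W\to Y/R[X_i]$ from a wedge of $(i+1)$-cells. By Lemma \ref{lem:hur}, their images in $\pi_{i+1}(R\wedge\Sigma F_i)$ come from $\pi_i(F_i)=\pi_{i+1}(P,X_i)$. Attach $(i+1)$-cells to $X_i$ along such preimages, obtaining $X_{i+1}\to P$. This map is still $(q+1)$-connected. The systems $R[X_{i+1}]$ and $Y$ are the pullbacks of $R\to R/R[X_i]$ to $W$ and to $Y/R[X_i]$ respectively. So we obtain a lift $R[X_{i+1}]\to Y$. Its cofibre is that of $W\to Y/R[X_i]$, which is $(i+2)$-connective.

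We modify the last step. The complex $X_{n-1}$ has dimension at most $n-1$. Thus the chain complex of $Y/R[X_{n-1}]$ is equivalent to a projective complex in degrees $\le n$ with no homology below degree $n$, hence to a projective module in degree $n$. Wedging $X_{n-1}$ with trivially mapped $(n-1)$-spheres adds a free module to it. By Eilenberg's swindle, allowing infinitely many spheres, we can make it free. If we now take a basis as generating set, then $Y/R[X_n]$ is acyclic and therefore zero.

Put $X=X_n$. Its fundamental group is finitely presented and its chain complex is that of $Y$. So it is finitely dominated by Wall's criterion \cite{WallF}.
\end{proof}

The next lemma shows that only half of Poincar\'e duality has to be checked.

\begin{lemma}\label{lem:half}
Let $B$ be finitely dominated, and let $c_i(N)\colon H^i(B;N)\to H_{n-i}(B;N')$ be cap product with a class in $H_n(B;\z')$. If $c_i(N)$ is surjective (injective) for all $N$, then $c_{n-i}(N)$ is injective (surjective) for all $N$.
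\end{lemma}

\begin{proof}
The functor $N^\vee=\Hom_\z(N,\mathbb Q/\z)$ is exact and faithful. It interchanges homology and cohomology of $B$, since the chain modules can be taken finitely generated and projective. By graded commutativity of the cup product, $c_{n-i}(N)^\vee=\pm c_i((N')^\vee)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PD}]
Take $R=R_m$. Proposition \ref{prop:lift} gives the injectivity and the realization of isomorphisms. It remains to realize a nonsingular triple $(P,\xi,\tau)$.

\emph{Step 1: reduction to a finite complex.} Choose a finite subcomplex $B\subset P$ containing the $(q+1)$-skeleton, and a class $\tau_B\in H_n(B;\xi)$ mapping to $\tau$. Let $t_B$ be its image in $H_n(B;\z')$. We claim that \eqref{eq:ns} holds for $(B,t_B)$ once $B$ is large enough.

For $i=q$ the groups of $B$ and $P$ agree. For $i=q+1$, let $T$ be the cokernel of $C^q(P;\Lambda)\to C^{q+1}(P;\Lambda)$. The cellular $(q+1)$-cycles with coefficients in $N$ form the group $\Hom_\Lambda(T,N)$. Thus each of them is the image of one cycle $z$, with coefficients in $T$, under a change of coefficients. By assumption $[z]=c\cap t$ for some $c\in H^{n-q-1}(P;T')$. This one equation holds in a finite subcomplex, and the claim follows by naturality in $N$.

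By Lemma \ref{lem:half}, we now have for all $N$ that
\begin{equation}\label{eq:B}
H^{n-i}(B;N)\xrightarrow{\cap t_B}H_i(B;N')\to H_i(P;N')
\end{equation}
is surjective for $i=q+1$ and injective for $i=q$.

\emph{Step 2: the dual of $B$.} For $x\in B$, let $D_x$ be the system on $P$ which corepresents the spectrum valued functor $Z\mapsto\Sigma^{-n}Z_x\otimes\xi_x$. It is a single $n$-cell. Put $D=\mathrm{holim}_{x\in B}D_x$. Since $B$ is finite, $D$ is a finite cell system with one $(n-k)$-cell for each $k$-cell of $B$, and
$$[D,Z]\cong H_n(B;Z\otimes\xi)$$
for all $Z$. Let $u\in H_n(B;D\otimes\xi)$ correspond to the identity. Cap product with $u$, followed by $B\subset P$, is an isomorphism
$$H^{n-i}(B;N)\cong H_i(P;D\otimes N').$$
Indeed, it is natural for finite complexes $B$ over $P$, both sides are cohomology theories in $B$, and it is bijective for a point.

The class $\tau_B$ corresponds to a map $D\to R$. This map carries $u$ to $\tau_B$, so it induces \eqref{eq:B} on homology. Its cofibre $C$ therefore satisfies
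\begin{equation}\label{eq:gap}
H_{q+1}(P;C\otimes N)=0\quad\text{for all }N.
\end{equation}

\emph{Step 3: cutting the cofibre in the middle.} The system $C$ has a cell structure with finite $(q+1)$-skeleton $C^{(q+1)}$. Let $(C_*,d_*)$ be its chain complex. By \eqref{eq:gap}, the sequence $C_{q+2}\to C_{q+1}\to C_q$ is exact and $\mathrm{Tor}_1^\Lambda(\coker d_{q+1},N)=0$ for all $N$. So $\coker d_{q+1}$ is flat and finitely presented, hence projective. With $Q=\ker d_{q+1}$ we obtain a split exact sequence of finitely generated projective modules
\begin{equation}\label{eq:split}
0\to Q\to C_{q+1}\to C_q\to\coker d_{q+1}\to0.
\end{equation}

The map $d_{q+2}$ sends $\pi_{q+2}(C/C^{(q+1)})=\coker d_{q+3}$ onto $Q$. Choose a splitting. It defines a map to $C/C^{(q+1)}$ from the retract of a finite wedge of $(q+2)$-cells which corresponds to $Q$. The cofibre $C^+$ of this map is $(q+2)$-connective. Let $Y$ be the fibre of $R\to C\to C^+$.

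Then $Y\to R$ is $(q+1)$-connected, and $D\to R$ factors through $Y$. The system $Y/D$ is the fibre of $C\to C^+$, so its chain complex is
$$0\to Q\to C_{q+1}\to C_q\to C_{q-1}\to\cdots.$$
Since $q+2\le n$, the system $Y$ satisfies the hypotheses of Lemma \ref{lem:desusp}. By \eqref{eq:split}, the map
\begin{equation}\label{eq:DY}
H_i(P;D\otimes N)\to H_i(P;Y\otimes N)
\end{equation}
is bijective for $i\ge q+1$ and all $N$.

\emph{Step 4: the complex.} Write $Y\simeq R[X]$ by Lemma \ref{lem:desusp}, and let $[X]$ be the image of $u$ in $H_n(P;Y\otimes\xi)=H_n(X;\xi)$. It maps to $\tau$. For $k\le q$ the groups $H^k(-;N)$ of $B$, $P$ and $X$ agree. Hence \eqref{eq:DY} says that
$$\cap[X]\colon H^k(X;N)\to H_{n-k}(X;N')$$
is bijective for $k\le n-q-1$. If $n$ is even and $k=q$, this map is $\cap\,t$. It is surjective for all $N$ by assumption, and hence bijective by Lemma \ref{lem:half}. So we have duality for $k\le q$, and by Lemma \ref{lem:half} also for $k\ge n-q$. Thus $X$ is a Poincar\'e complex with middle triple $(P,\xi,\tau)$.
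\end{proof}

\section{Proof of Theorem \ref{thm:precise}}

From now on $n=5$ and everything is oriented. We keep the notation $\pi$, $A$, $A_0$, $K$ of section 2.

The $3$-type of $BSTop$ is $K(\z/2,2)$, so $BSTop\to BSG$ induces a map $K(\z/2,2)\to BGL_1R_2$. Through it, $w$ determines an $R_2$-line $\xi^+$ on $P$ refining $\xi$. We obtain an exact sequence
$$E_6(P)\xrightarrow{\partial}H_3(P;\z/2)\xrightarrow{\eta^2}H_5(P;\xi^+)\to E_5(P)\xrightarrow{\partial}H_2(P;\z/2).$$
As in \eqref{eq:E}, the composite $\partial\eta\colon H_{i+2}(P;\z/2)\to H_i(P;\z/2)$ is dual to $Sq^2+w$. In particular $\partial j(a)$ is the Hurewicz image of $a$. For a manifold $M$, the $R_2$-line of the normal bundle is $\xi^+$. So its fundamental class lifts to $H_5(M;\xi^+)$, and $\partial\tau=0$. Put
$$U=\mathrm{im}\bigl(w_*\colon H_1(\pi;A/2A)\to H_1(\pi;\z/2)\bigr).$$

\begin{lemma}\label{lem:eta}
As $x$ runs through the kernel of $H_3(P;\z/2)\to H_3(\pi;\z/2)$, the class $w\cap x$ runs through $U$. If $x$ lies in this kernel and $w\cap x=0$, then $\eta^2x=0$.
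\end{lemma}

\begin{proof}
Taking homology along the fibres of $P\to B\pi$ gives a map $\partial\colon\mathcal E\to\mathcal H$ of local systems of spectra on $B\pi$, with $\pi_i\mathcal E=E_i(K)$ and $\pi_i\mathcal H=H_{i-3}(K;\z/2)$. On $H_6(B\pi;-)$ it induces $\partial\colon E_6(P)\to H_3(P;\z/2)$.

Let $\mathcal H_{\ge5}$ be the $5$-connective cover. The kernel in the statement is the image of $H_6(B\pi;\mathcal H_{\ge5})$. This group maps onto $H_1(\pi;\pi_5\mathcal H)=H_1(\pi;A/2A)$, and cap product with $w$ is the composite of this surjection with $w_*$. This proves the first assertion.

Let $\mathcal E_0$ and $\mathcal H_0$ be obtained from the $5$-connective covers by restricting $\pi_5$ to the subgroups $j(A_0)$ and $A_0/2A$. The cofibre of $\mathcal H_0\to\mathcal H_{\ge5}$ is $\Sigma^5H(A/A_0)$. So if $w\cap x=0$, then $x$ comes from $H_6(B\pi;\mathcal H_0)$.

The map $\partial\colon\mathcal E_0\to\mathcal H_0$ is bijective on $\pi_5$, by Lemma \ref{lem:j} for $K$ and the formula for $\partial j$. To show that it is onto on $\pi_6$, it suffices to show that $\partial\eta\colon H_5(K;\z/2)\to H_3(K;\z/2)$ is onto. By passing to direct limits we may take $A$ finitely generated as a group. By \cite{Serre}, $H^*(K;\z/2)$ is then a polynomial ring, and $Sq^2$ sends a basis of $H^3$ to distinct polynomial generators. Since multiples of $w$ are decomposable, $Sq^2+w$ is injective on $H^3$, as required.

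Thus the fibre of $\mathcal E_0\to\mathcal H_0$ is $6$-connective, and $H_6(B\pi;\mathcal E_0)\to H_6(B\pi;\mathcal H_0)$ is onto. So $x$ lies in the image of $\partial$.
\end{proof}

We use the following results of Ranicki \cite[\S\S15--19]{Ranicki}; see also \cite{KMM}. There are homotopy functors $\Str_k$ with natural exact sequences
$$H_k(B;\LL\langle1\rangle)\to L_k(\z\pi_1B)\to\Str_k(B)\to H_{k-1}(B;\LL\langle1\rangle)\to\cdots.$$
The homotopy groups of $\LL\langle1\rangle$ below degree $6$ are $\z/2$ in degree $2$ and $\z$ in degree $4$.
\begin{itemize}
\item[(S1)] A finite $5$-dimensional Poincar\'e complex $X$ has a total surgery obstruction $s(X)\in\Str_5(X)$, which vanishes exactly when $X$ is homotopy equivalent to a closed topological manifold. For $X\to B$, its image in $\Str_5(B)$ is additive and invariant under Poincar\'e bordism. Its image in $H_2(X;\z/2)$ is dual to the first obstruction $e\in H^3(X;\z/2)$ to a topological reduction of the Spivak fibration.
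\item[(S2)] The structure set of a closed $5$-manifold $M$ is in bijection with $\Str_6(M)$. The image of a structure in $H_3(M;\z/2)$ is dual to the Kervaire class $k\in H^2(M;\z/2)$ of its normal invariant.
\end{itemize}
For a Farrell--Jones group with $\cd\pi\le4$ we have $\Str_k(B\pi)=H_k(B\pi;\LL/\LL\langle1\rangle)=0$ for $k\ge5$. Hence $\Str_k(B)=H_k(B\pi,B;\LL\langle1\rangle)$ for $k\ge5$ and $\pi_1B=\pi$. The pair $(B\pi,B)$ is $2$-connected, so
\begin{equation}\label{eq:S}
\Str_5(B)=H_0(\pi;\pi_2B\otimes\z/2),\qquad \Str_6(B)=H_4(B\pi,B;\z/2).
\end{equation}
For such a group the complexes given by Theorem \ref{thm:PD} are finite. A nonsingular triple therefore has an obstruction $s(\tau)\in\Str_5(P)=H_0(\pi;A/2A)$, which vanishes exactly when the triple belongs to a manifold.

\begin{lemma}\label{lem:s}
Let $\pi$ be a Farrell--Jones group with $\cd\pi\le4$, and let $(P,\xi,\tau)$ be nonsingular. Then $w(s(\tau))=0$, and $s(\tau+j(a))=s(\tau)+[a]$ for $a\in A_0$.
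\end{lemma}

\begin{proof}
Let $X$ realize $\tau$. By (S1) and Wu's formula, $w(s(\tau))=\langle Sq^2e,[X]\rangle$. The universal class $e\in H^3(BSG;\z/2)$ is pulled back from the bottom class of $B(G/PL)$, whose first $k$-invariant is $\beta Sq^2$, with $\beta$ the integral Bockstein (Sullivan; see \cite{MM}). So $Sq^2e$ lifts to the finite group $H^5(BSG;\z)$. As $H^5(X;\z)=\z$, this lift vanishes on $X$.

Let $J$ realize the triple $(\CP^\infty,R_1,j(c))$, where $c$ generates $\pi_2$. (Such complexes were found by Gitler and Stasheff \cite{GS}.) Since $\partial j(c)\ne0$, it is not homotopy equivalent to a manifold, so $s(J)=[c]$.

Let $X_a$ realize $\tau+j(a)$. The connected sums $X\#J$ and $X_a\#J$ have the $2$-type $\hat P$ of $P\vee S^2$, with $\pi_2=A\oplus\Lambda c$. A connected sum is Poincar\'e bordant over the wedge to the disjoint union. So their classes in $E_5(\hat P)$ are $\tau+j(c)$ and $\tau+j(a+c)$, and their obstructions are $s(\tau)+[c]$ and $s(\tau+j(a))+[c]$.

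Let $\theta$ be the self-equivalence of $\hat P$ which is the identity on $P$ and sends $c$ to $a+c$. Since $w(a)=0$, it is covered by an equivalence of lines which is the identity over $P$. It is then an isomorphism between the two triples, and by Theorem \ref{thm:PD} it is induced by a homotopy equivalence $X\#J\to X_a\#J$. Therefore
$$s(\tau+j(a))+[c]=\theta_*(s(\tau)+[c])=s(\tau)+[a]+[c].\qedhere$$
\end{proof}

In the next two lemmas $\pi$ is admissible and $M$ is a manifold with middle triple $(P,\xi,\tau)$. When we say that another manifold has a given triple, an identification is understood to be fixed.

\begin{lemma}\label{lem:str}
The Kirby--Siebenmann invariants of the manifolds with triple $(P,\xi,\tau)$ form the coset $KS(M)+U$. If $M'$ has this triple and $KS(M')=KS(M)$, then the identity of the triple is induced by a homeomorphism $M'\to M$.
\end{lemma}

\begin{proof}
By (S2) and \eqref{eq:S}, sending a homotopy equivalence $f\colon M'\to M$ to $x=k\cap[M]$ identifies the structure set of $M$ with the kernel of $H_3(M;\z/2)\to H_3(\pi;\z/2)$. This kernel maps onto the one in Lemma \ref{lem:eta}.

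The normal invariant of $f$ is a pair $(k,l)\in H^2(M;\z/2)\times H^4(M;\z)$, and the Kirby--Siebenmann classes differ by $k^2+l$ mod $2$ \cite{KiS,MM}. By the formula of Taylor and Williams \cite{TW}, the component of the $2$-local surgery obstruction in $H_1(\pi;\z_{(2)})$ is $l\cap[M]$. It vanishes, so $l\equiv0$ mod $2$. For $y\in H^1(M;\z/2)$ we have
$$wky=Sq^2(ky)=k^2y+Sq^1(ky^2)=k^2y,$$
so $k^2=wk$. Hence $KS(M')-KS(M)=w\cap x$. The first assertion now follows from Theorem \ref{thm:PD} and Lemma \ref{lem:eta}.

For the second, let $f$ induce the identity of the triple. Then $w\cap x=0$. By Lemma \ref{lem:eta} the fundamental classes $[M]$ and $[M]+\eta^2x$ in $H_5(M;\xi^+)$ have the same image in $H_5(P;\xi^+)$. Proposition \ref{prop:lift}, with $R=R_2$, gives a self-equivalence $h$ of $M$ over $P$ with $h_*[M]=[M]+\eta^2x$. It also induces the identity of the triple.

We compute the Kervaire class of $h$. Its normal invariant consists of the bundles $\nu_M$ and $(h^{-1})^*\nu_M$, with the fibre homotopy equivalence which matches their spherical fundamental classes. Pass to the $3$-types of $BSTop$ and $BSG$. The fibre $G/Top$ is then replaced by $K(\z/2,2)$, and the normal invariant by its Kervaire class. Since $h$ is a map over $P$, both truncated bundles are identified with $w$. The fibre homotopy equivalence becomes an automorphism of the line $\xi^+$ on $M$, namely the unit $v\in H^0(M;R_2)$ with $v\cap[M]=h_*[M]$. By Lemma \ref{lem:dual}, $v=1+\eta^2k$. As $\eta^2$ generates $\pi_2(G)\cong\pi_2(G/Top)$, the Kervaire class of $h$ is $k$.

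So $h$ and $f$ agree in the structure set, and $h^{-1}f$ is homotopic to a homeomorphism.
\end{proof}

Suppose that $A_0\ne A$, and fix $b\in A$ with $w(b)=1$. For $g\in\pi$, the element $(g-1)b$ lies in $A_0$ and vanishes in $H_0(\pi;A/2A)$. By Lemma \ref{lem:s} there is a manifold $M_g$ with class $\tau+j((g-1)b)$.

\begin{lemma}\label{lem:ks}
$KS(M_g)\equiv KS(M)+[g]\pmod U$.
\end{lemma}

\begin{proof}
We begin with a special case. Let $Y_0=(S^1\times S^4)\#(S^2\tilde\times S^3)$, where the second summand is the nontrivial $S^3$-bundle over $S^2$. Then $\pi_1=\langle z\rangle$, $\pi_2=\z[z^{\pm1}]c$ and $w(c)=1$. Its class $\tau$ is zero, because $Y_0$ bounds a thickening of $S^1\vee S^2$ with the same $2$-type. Let $Y_1$ be a manifold with class $j((z-1)c)$.

This class is not zero. Otherwise the Wang sequence gives $j((z-1)c)=(z-1)y$ in $E_5(K_0)$ for some $y$, where $K_0=K(\pi_2Y_0,2)$. Applying $\partial$ and cancelling $z-1$ gives $\partial y=c$ mod $2$, so $w(\partial y)=1$. But $w$ lifts to a map $K_0\to\CP^\infty$, and \eqref{eq:E} shows that $E_5(\CP^\infty)=0$ for the nontrivial line. So $w(\partial y)=0$, a contradiction.

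Thus $Y_1$ and $Y_0$ are not homeomorphic. They have the same $\pi_1$, $\pi_2$ and $w_2$. In both cases $t=0$, so the cup product on $H^2$ of the universal cover vanishes. By \cite[Theorem 1]{KS} these data and $KS$ determine a closed oriented $5$-manifold with free $\pi_1$ and torsion free $\pi_2$. Hence $KS(Y_1)=[z]$.

In the general case, remove tubular neighbourhoods of circles representing $g$ and $z$ from $M_g$ and $Y_1$, and glue the boundaries to get an oriented manifold $M''$. There is a bordism $W\simeq M_g\cup_{S^1}Y_1$ from $M_g\sqcup Y_1$ to $M''$, and $M''\to W$ is $3$-connected. The map $S^1\vee S^2\to Y_1$ induces an equivalence of $2$-types, so its pushout $M_g\vee S^2\to W$ does too. Thus $M''$ has the $2$-type of $P\vee S^2$, with $\pi_2=A\oplus\Lambda c$ and $w(c)=1$.

By bordism invariance, $KS(M'')=KS(M_g)+[g]$, and the class of $M''$ is
$$\tau+j((g-1)b)+j((g-1)c)=\tau+j((g-1)(b+c))=\tau.$$
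The last equality holds by Lemma \ref{lem:j}, because $w(b+c)=0$. So $M''$ has the same middle triple as $M\#(S^2\tilde\times S^3)$. Adding a free summand to $A$ does not change $U$, and Lemma \ref{lem:str} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
(1) Identify the pairs $(P,\xi)$ of $M$ and $M'$ by the given isomorphism. Then $\tau'=\tau+j(a)$ for some $a\in A_0$, and $a$ vanishes in $H_0(\pi;A/2A)$ by Lemma \ref{lem:s}.

If $A_0=A$, then $j(a)=0$ by Lemma \ref{lem:j}, and $U=0$. Lemma \ref{lem:str} shows that $KS$ is preserved and provides the homeomorphism.

If $A_0\ne A$, assume that $KS(M')=KS(M)$, which is clearly necessary. There is an exact sequence
$$H_1(\pi;A/2A)\xrightarrow{w_*}H_1(\pi;\z/2)\xrightarrow{\delta}H_0(\pi;A_0/2A)\to H_0(\pi;A/2A),$$
with $\delta[g]=[(g-1)b]$. So $[a]=\delta[g]$ for some $g$, and $M'$ has the triple of $M_g$. By Lemmas \ref{lem:str} and \ref{lem:ks}, $[g]\in U=\ker\delta$. Therefore $j(a)=0$, and Lemma \ref{lem:str} applies again.

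(2) Lift $\bar\tau$ to a class $\tau$. By Lemma \ref{lem:s}, $s(\tau)$ is represented by some $a\in A_0$, and $\tau+j(a)$ belongs to a manifold $M$. This uses only $\cd\pi\le4$. If $\pi$ is admissible and $A_0\ne A$, the manifolds $M_g$ have the same reduced triple. By Lemma \ref{lem:ks} their Kirby--Siebenmann invariants meet every coset of $U$, and by Lemma \ref{lem:str} every element of each coset occurs.

(3) By \cite{KiS}, the isotopy classes of smoothings of $M$ form a torsor under $H^3(M;\z/2)\cong H_2(M;\z/2)$. The quotient of this group by the spherical classes is $H_2(\pi;\z/2)$. So it suffices to change a given smoothing by any $a\in A$, using a homeomorphism homotopic to the identity.

Embed a sphere representing $a$ in the interior of $M\times I$, and collapse onto the Thom space $S^4\cup e^6$ of its normal bundle. The generator of $\pi_4(G/Top)$ extends over this space, because $\pi_5(G/Top)=0$. We obtain a normal map to $M\times I$ relative to the boundary, with relative Kirby--Siebenmann class dual to $a$. It is supported in a simply connected region. Hence its surgery obstruction comes from $L_6(\z)$, and can be removed by adding the Kervaire surgery problem. Surgery and the topological $s$-cobordism theorem now give the required homeomorphism.
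\end{proof}

\section{Proof of Theorem \ref{thm:link}}

Let $L$ have $k$ components and group $\pi$. The manifold $M(L)$ obtained by surgery is the union of the exterior of $L$ and $k$ copies of $S^1\times D^4$, whose cores represent the meridians. The inclusion of the exterior is $3$-connected, and its spin structure extends uniquely to $M(L)$. By Alexander duality $H_2(M(L);\z)=0$, and the meridians form a basis of $H_1(M(L);\z)$. They normally generate $\pi$. This proves that the conditions in the theorem are necessary, and also that $H_2(\pi;\z/2)=0$.

\begin{proof}[Proof of Theorem \ref{thm:link}]
Isotopic links clearly have isomorphic invariants. Conversely, let $L$ and $L'$ be smooth with $\psi(L)\cong\psi(L')$. By parts (1) and (3) of Theorem \ref{thm:precise}, the isomorphism is induced by a diffeomorphism $M(L)\to M(L')$. A spin structure is the same as an oriented trivialization of the $R_1$-line, so the diffeomorphism preserves the spin structures.

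It sends the cores to circles freely homotopic to the cores of $M(L')$. In dimension $5$, homotopic embeddings of a closed $1$-manifold are isotopic, and the two framings of a circle are distinguished by the spin structure. After an isotopy the diffeomorphism therefore matches the copies of $S^1\times D^4$. Reversing the surgeries gives an orientation preserving diffeomorphism of $S^5$ carrying $L$ to $L'$. As in \cite[section 4]{KS}, it is isotopic to the identity by the theorems of Cerf and Kervaire--Milnor.

For the realization, Theorem \ref{thm:precise}(2) gives a topological spin manifold $M$ with the prescribed reduced triple. Do surgery on circles representing the $\mu_i$, framed so that the spin structure extends. The result is simply connected and has $H_2=0$, so it is homeomorphic to $S^5$. The dual $3$-spheres form a locally flat link $L$ with $M(L)=M$ and meridians $\mu_i$.
\end{proof}

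\section{Appendix}

Let $\pi$ be admissible with $\cd\pi\le2$, and let $A$ be a $\Lambda$-module which is torsion free as a group. In this section undecorated tensor products are over $\z$. Let $\Gamma A\subset A\otimes A$ be the group of symmetric tensors, and let $\rho\colon\Gamma A\to A/2A$ be given by $\rho(a\otimes a)=a$. Its kernel $S^2A$ is spanned by the tensors $a\otimes b+b\otimes a$. Call a class $\sigma$ in $H_1(\pi;\Gamma A)$ or $H_1(\pi;S^2A)$ \emph{nonsingular} if, for all $N$, the map
$$\Hom_\Lambda(A,N)\to H_1(\pi;A\otimes N),\qquad\varphi\mapsto(1\otimes\varphi)_*\sigma$$
is onto.

\begin{proposition}\label{prop:two}
The oriented homeomorphism classes of closed topological $5$-manifolds with group $\pi$, $w_2=0$ and torsion free $\pi_2$ correspond bijectively to the pairs $(A,\sigma)$, where $A$ is a finitely presented $\Lambda$-module, torsion free as a group, and $\sigma\in H_1(\pi;S^2A)$ is nonsingular. Pairs are taken up to isomorphisms covering automorphisms of $\pi$.
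\end{proposition}

\begin{proof}
Since $H^3(\pi;A)=0$, the module $A$ determines $P$, and $P\to B\pi$ has a section. A finite $2$-complex with group $\pi$ has finitely generated projective $\pi_2$. So $A$ is finitely presented if $P$ has finite $3$-skeleton. Conversely, suppose that $A$ is finitely presented. Map a finite presentation complex of $\pi$ to $P$ through the section, and add $2$-spheres generating $A$. The kernel on $\pi_2$ is finitely generated, and killing it gives a finite $3$-skeleton.

The homology of $K$ is torsion free and vanishes in odd degrees, and $H_4(K)=\Gamma A$. Hence $H_5(P;\z)=H_1(\pi;\Gamma A)$ and $H_3(P;N)=H_1(\pi;A\otimes N)$. The restriction $H^2(P;N)\to\Hom_\Lambda(A,N)$ is onto, and a class restricting to $\varphi$ acts on $H_4(K)$ by $1\otimes\varphi$. So the two notions of nonsingularity agree.

For $w=0$, the map $d\colon H_4(K;\z)\to H_2(K;\z/2)$ is $\rho$. It follows that $E_3(K)=0$ and $E_4(K)=S^2A$. Also $E_5(K)=j(A)$, since the tensors $a\otimes a$ generate $\Gamma A$. The spectral sequence of $P\to B\pi$ now gives
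$$E_5(P)/j(A)\cong H_1(\pi;S^2A).$$
Under this identification, isomorphisms of $(P,\xi)$ act through their effect on $\pi$ and $A$. Apply Theorem \ref{thm:precise}.
\end{proof}

Now let $\pi$ be free on $g_1,\dots,g_k$. By \cite[Lemma 1]{KS}, a generalized Milnor pairing can be described by $A$, a homomorphism $w\colon A\to\z/2$, and symmetric forms $I_1,\dots,I_k$ on $\Hom_\z(A,\mathbb Q)$.

\begin{proposition}
These data come from a closed oriented topological $5$-manifold if and only if $A$ is finitely presented, $w$ is $\pi$-invariant, and there are $\sigma_1,\dots,\sigma_k\in\Gamma A$ such that
$$I_i(\alpha,\beta)=(\alpha\otimes\beta)(\sigma_i),\qquad\sum_i(g_i-1)\sigma_i=0,\qquad\rho(\sigma_i)=(w\otimes1)(\sigma_i),$$
and the class $(\sigma_1,\dots,\sigma_k)\in H_1(\pi;\Gamma A)$ is nonsingular.
\end{proposition}

\begin{proof}
The classes in $H^2(P;\z/2)$ are the invariant homomorphisms $A\to\z/2$. The Wang sequence identifies $H_5(P;\z)$ with the tuples satisfying the second equation. For a manifold, the first equation is the definition of the $I_i$. The Wang sequence also embeds $H_3(P;\z/2)$ in $(A/2A)^k$, and in these terms $d$ is given by $\rho+w\otimes1$ on each component. Thus the third equation says that $dt=0$. The result follows from Remark \ref{rem:Wu} and the first two paragraphs of the preceding proof.
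\end{proof}

\begin{eg}
Let $\pi=\z^2=\langle x,y\rangle$, and let $A_1\cong\z[1/3]$ be the cokernel of $(x-3,\,y-1)\colon F_1=\Lambda^2\to F_0=\Lambda$. Let $A_2$ be the cokernel of the dual map $F_0^*\to F_1^*$. It is isomorphic to an ideal of $\Lambda$, so $A=A_1\oplus A_2$ is torsion free. The identity tensors in $F_i\otimes_\Lambda F_i^*$, $i=0,1$, form a $1$-cycle in the tensor product of the two presentations. It defines a class
$$\sigma\in\mathrm{Tor}_1^\Lambda(A_1,A_2)=H_1(\pi;A_1\otimes A_2)\subset H_1(\pi;S^2A).$$
This class is nonsingular, since $\Hom_\Lambda(A_2,N)=\ker(F_1\otimes_\Lambda N\to F_0\otimes_\Lambda N)$ maps onto $\mathrm{Tor}^\Lambda_1(A_1,N)$, and likewise with $A_1$ and $A_2$ interchanged.

The element $x$ acts on $\Gamma A_1$ by $9$, so $H_2(\pi;\Gamma A_1)=0$, whereas $H_2(\pi;A_1/2A_1)=\z/2$. Hence there is a nonzero class $\delta$ in the summand $H_1(\pi;S^2A_1)$ which vanishes in $H_1(\pi;\Gamma A)$. By Proposition \ref{prop:two}, $\sigma$ and $\sigma+\delta$ are realized by spin manifolds with the same $P$ and the same $t$. In particular their universal covers have the same cup product on $H^2$. But no orientation preserving homotopy equivalence between them induces the identity of $\pi$ and $A$. So for $\pi=\z^2$ the class $\bar\tau$ in Theorem \ref{thm:precise}(1) cannot be replaced by $t$.
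\end{eg}

\end{document}
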